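\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ee}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{say}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Vanishing viscosity solutions of hyperbolic systems on networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On each edge of a finite network we take a system $u_t+A(u)u_x=\ee u_{xx}$ with $A$ strictly hyperbolic. The edges are coupled by junction conditions of Dirichlet and nonlinear Kirchhoff--Robin type. The systems need not be conservative or genuinely nonlinear, and the junctions may be characteristic.

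If an explicit determinant has no zeros in the closed right half plane, then solutions with small $BV$ data satisfy a total variation bound and an $L^1$ stability estimate, traces included, uniformly in $\ee$. The determinant condition is also necessary for that estimate.

As $\ee\to0^+$ the whole family converges in $L^1$. The limit is the unique solution of the hyperbolic system whose traces can be joined by stationary junction layers. Every transversal noncharacteristic coupling condition arises in this way, including the equal pressure and equal momentum flux conditions for gas pipelines.
\end{abstract}

\section{Introduction}

We study systems
\begin{equation}\label{hyp}
u^e_t+A_e(u^e)u^e_x=0,\qquad x\in I_e,\quad u^e\in\R^{n_e},
\end{equation}
posed on the edges $I_e$ of a finite network and coupled through their traces. Each edge is a compact interval or a half line. The matrix $A_e$ is smooth near a reference state, which we translate to $0$, and $A_e(0)$ has real distinct eigenvalues. One of them may be zero.

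Such problems model pipelines, canals, arteries and roads; see the survey \cite{BCGHP}. Conservation alone does not usually determine the solution at a junction, and competing coupling conditions are in use. For gas flow these include equal pressure \cite{BHK}, equal momentum flux \cite{CG}, and the condition of \cite{HHW}. Once a transversal coupling condition is postulated, front tracking gives well posedness for genuinely nonlinear or linearly degenerate fields \cite{CG,CHS}. One would like to know whether these solutions are limits of viscous ones, and which coupling a given viscous model selects.

On the real line the vanishing viscosity problem was solved by Bianchini and Bressan \cite{BB}. Dirichlet data were treated in \cite{AB} on a half line, and in \cite{Sp} for triangular $2\times2$ systems on an interval. For physical viscosity and one boundary, \cite{AMS} constructs hyperbolic solutions compatible with the boundary layers, and \cite{MV} proves the inviscid limit for the barotropic outflow problem. In all of these works the boundary data are prescribed. At a junction they are unknown, and they depend on the solution on all the adjacent edges.

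On networks, the viscous limit is known for scalar conservation laws \cite{CoG,ACD} and for linear transport equations \cite{GN}. The nonlinear theory rests on the $L^1$ contraction, which systems lack. Linear transmission problems and problems with Neumann conditions were studied by Evans function methods in \cite{F,GMWZ}, without shocks. For isentropic gas networks, a kinetic approximation was shown in \cite{H} to yield weak solutions by compensated compactness. We know of no uniform $BV$ or $L^1$ estimate, and no convergence theorem in the presence of shocks, for the viscous approximation of general nonlinear systems at a junction. This paper supplies both.

Let $\Gamma$ be the disjoint union of the edges and $\ell$ their minimal length. We call $\Gamma$ a \emph{star} if $\ell=\infty$. The finite endpoints of the edges are the \emph{ends}, and $d(x)$ is the distance from $x$ to the nearest end. If $i$ is an end of $I_e$, we denote by $u_i(x)$ the value of $u^e$ at distance $x$ from $i$. We set $A_i=A_e$ for a left end and $A_i=-A_e$ for a right end. Boldface collects all the ends:
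\[
\bu(x)=(u_i(x))_i\in\R^N,\qquad \bA=\mathrm{diag}\,(A_i(0)).
\]
Fix a subspace $Y\subseteq\R^N$, a projection $\Pi$ onto $Y$, and a smooth map $g:Y\to Y$ with $g(0)=0$. Dropping the index $e$, the viscous problem is
\begin{equation}\label{visc}
\left\{\begin{array}{l}
u^\ee_t+A(u^\ee)u^\ee_x=\ee u^\ee_{xx}\quad\text{on }\Gamma,\qquad u^\ee(0)=\bar u,\\[1mm]
\bu^\ee(t,0)\in Y,\qquad \ee\,\Pi\,\bu^\ee_x(t,0)=g\big(\bu^\ee(t,0)\big).
\end{array}\right.
\end{equation}
The topology of the network is encoded in $\Pi$ and $g$. By a solution we mean a function which is smooth for $t>0$, attains $\bar u$ in $L^1_{loc}$, and has $u^\ee$ and $\sqrt t\,u^\ee_x$ bounded on bounded time intervals. We write $\|u\|_{BV}=\|u\|_\infty+\sum_e\mathrm{Tot\,Var}\,u^e$.

For $\mathrm{Re}\,s\ge0$ and $\lambda\in\R$ let $\nu_\lambda(s)=\sqrt{s+\lambda^2/4}-\lambda/2$, with the principal square root. Define the matrix $\nu_{\bA}(s)$ by diagonalizing $\bA$, and set
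\[
M(s)=Dg(0)+\Pi\,\nu_{\bA}(s)\big|_Y .
\]
Our hypothesis on the coupling is
\begin{equation}\label{Lop}
\det M(s)\neq0\qquad\text{whenever }\mathrm{Re}\,s\ge0 .
\end{equation}

\begin{teo}\label{T1}
Assume \eqref{Lop}. Let $T<\infty$, or $T=\infty$ if $\Gamma$ is a star. There are $\delta,\ee_0,C_0>0$ with the following property. For $\ee\le\ee_0$ and $\|\bar u\|_{BV}\le\delta$, problem \eqref{visc} has a unique solution up to time $T$, and
\begin{gather}
\|u^\ee(t)\|_{BV}\le C_0\|\bar u\|_{BV},\label{bv}\\
\|u^\ee(t)-u^\ee(t')\|_{L^1}\le C_0\big(|t-t'|+\sqrt{\ee|t-t'|}\,\big).\label{time}
\end{gather}
Two such solutions $u^\ee,v^\ee$ with data $\bar u,\bar v$ satisfy
\begin{equation}\label{stab}
\sup_t\|u^\ee(t)-v^\ee(t)\|_{L^1}+\int_0^T|\bu^\ee-\mathbf v^\ee|(t,0)\,dt\le C_0\|\bar u-\bar v\|_{L^1}.
\end{equation}
Conversely, if \eqref{stab} holds for some $T,\delta,\ee_0,C_0$, then \eqref{Lop} holds. If $\det M$ has a zero with $\mathrm{Re}\,s>0$, then \eqref{bv} also fails for every choice of these constants.
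\end{teo}

To describe the limit, let $S_t$ be the Bianchini--Bressan semigroup on the line, recalled in Section \ref{s:limit}. We apply it to functions on $\Gamma$ edge by edge, after extending them by their traces. The large constant $\beta$ and the small constant $\delta_*$ below are fixed in Lemma \ref{local} and Section \ref{s:limit}.

\begin{say}\label{germ}
The \emph{germ} $\cG$ is the set of $U\in\R^N$ for which there is $V:[0,\infty[\,\to\R^N$, with $|U|+\|V\|_{BV}\le\delta_*$, such that
\begin{itemize}
\item[(i)] $A_i(V_i)V_i'=V_i''$ for every $i$, $V(0)\in Y$, and $\Pi V'(0)=g(V(0))$;
\item[(ii)] for every $i$, the Riemann datum with left state $V_i(\infty)$ and right state $U_i$ is stationary for the semigroup of $u_t+A_i(u)u_x=0$.
\end{itemize}
A \emph{$\cG$-solution} of \eqref{hyp} is a Lipschitz map $t\mapsto u(t)\in L^1(\Gamma)$, with small $BV$ norm, such that
\begin{itemize}
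\item[(a)] $u(\tau+h)=S_hu(\tau)$ on $\{d>\beta h\}$ for all $0\le\tau<\tau+h\le T$;
\item[(b)] $\bu(t,0^+)\in\cG$ for a.e.\ $t$.
\end{itemize}
\end{say}

The word germ comes from the scalar theory \cite{AKR}. For a single boundary, the combination of a layer and a stationary jump appears in \cite{AB,AMS}.

\begin{teo}\label{T2}
Under the assumptions of Theorem \ref{T1} there is $\delta'>0$ with the following property. If $\bar u\in L^1(\Gamma)$ and $\|\bar u\|_{BV}\le\delta'$, then $u^\ee(t)\to u(t)$ in $L^1(\Gamma)$ as $\ee\to0^+$, for every $t$. The limit is the only $\cG$-solution with $u(0)=\bar u$ and $\sup_t\|u(t)\|_{BV}\le C_0\delta'$. Two limits satisfy
\[
\|u(t)-v(t')\|_{L^1}\le C_0\big(\|\bar u-\bar v\|_{L^1}+|t-t'|\big).
\]
\end{teo}

The last theorem identifies two classes of couplings to which these results apply.

\begin{teo}\label{T3}
(1) Suppose that the edges carry $n\times n$ conservation laws with a common entropy whose Hessian at $0$ is positive definite. Write $A_i=Df_i$, with $f_i=\pm f_e$. At each vertex impose the Kirchhoff conditions
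\begin{equation}\label{Kir}
u_i(t,0)\text{ independent of }i,\qquad \sum_i\big(f_i(u_i)-\ee u_{i,x}\big)(t,0)=0,
\end{equation}
where $i$ runs over the ends at that vertex and $\sum_if_i(0)=0$. Then \eqref{Lop} holds if and only if, at each vertex, the eigenvectors of the matrices $A_i(0)$ with positive eigenvalues together span $\R^n$.

(2) Suppose that $\bA$ is invertible, with positive and negative spectral subspaces $\mathbb E_\pm$. Let $\Psi:\R^N\to\R^{\dim\mathbb E_+}$ be smooth, with $\Psi(0)=0$ and $D\Psi(0)|_{\mathbb E_+}$ invertible. Then $Y=\R^N$ and $g=(D\Psi(0)|_{\mathbb E_+})^{-1}\Psi$ satisfy \eqref{Lop}, and $\cG=\{\Psi=0\}$ near $0$.
\end{teo}

\begin{rem}
We treat only the identity viscosity matrix and data close to constant states. If the only zeros of $\det M$ lie on the imaginary axis, Theorem \ref{T1} shows that \eqref{stab} fails, but it does not decide whether \eqref{bv} holds.
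\end{rem}

Section \ref{s:par} contains the short time theory. In Section \ref{s:dec} we decompose derivatives of the solution along the invariant directions of the ordinary differential equation $p_x=A(u(t,x))p$. These directions depend nonlocally on $u(t,\cdot)$ and replace the center manifolds of \cite{BB}. The source terms then become two-point determinants with exponentially decaying weights.

In Section \ref{s:bv} we bound these determinants by weighted versions of the interaction and area functionals of \cite{BB}. Junction layers make the trace of $u_x$ nonintegrable in time, so the estimate has to be asymmetric: only one of the two factors is required to have an integrable trace. We then show that the traces of a perturbation approximately solve a Volterra equation with symbol $M(s)/\sqrt{s+1}$, and we invert this equation in $L^1$.

Section \ref{s:stab} completes the proof of Theorem \ref{T1}, and Section \ref{s:limit} proves Theorem \ref{T2}. Section \ref{s:ex} contains the proof of Theorem \ref{T3}, the application to pipelines, and an unstable Kirchhoff junction.

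\section{Parabolic estimates}\label{s:par}

Rescaling $t$ and $x$ by $\ee$ turns \eqref{visc} into
\begin{equation}\label{resc}
u_t+A(u)u_x=u_{xx},\qquad \bu(t,0)\in Y,\qquad\Pi\bu_x(t,0)=g(\bu(t,0)),
\end{equation}
on edges of length at least $L=\ell/\ee$. We assume $L\ge4$. In Sections \ref{s:par}--\ref{s:stab}, $C$ denotes constants that depend only on $A,\Pi,g$, and $\|\cdot\|_q$ is the $L^q$ norm in space. Condition \eqref{Lop} is first used in Section \ref{ss:junction}.

\subsection{The convolution kernels}

Given $f$ on $\Gamma$, extend each $f^e$ to $\R$ by repeated use of the reflection rule
\[
\mathbf f(-x)=(2\Pi-I)\mathbf f(x),\qquad x>0.
\]
After $k$ steps the extension is defined up to distance $kL$ from the edges, and its $L^1$, $L^\infty$ and $BV$ norms have grown by at most $C^k$. Let $E(t)f$ be the restriction to $\Gamma$ of its convolution with $G(t,x)=(4\pi t)^{-1/2}e^{-x^2/4t}$. Convolution preserves the reflection rule. Hence $E(t)$ is the heat semigroup with conditions $\bu(t,0)\in Y$, $\Pi\bu_x(t,0)=0$.

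For $b\in Y$, define $K(t)b$ in the same way from point masses $b_i$ at the ends, which the reflection doubles. Summing Gaussians, we obtain for $0<t\le1$ and $q=1,\infty$
\begin{equation}\label{ker}
\begin{gathered}
\|E(t)f\|_q+\sqrt t\,\|\partial_xE(t)f\|_q\le C\|f\|_q,\\
\|\partial_xE(t)f\|_1+t^{-1/2}\|(E(t)-I)f\|_1\le C\|f\|_{BV},\\
\|K(t)\|_1+\sqrt t\,\|K_x(t)\|_1+\sup_x\int_0^1|K_x(t',x)|\,dt'\le C.
\end{gathered}
\end{equation}
The last bound uses $\int_0^\infty|G_x(t,x)|\,dt\le1/2$. The same estimates hold after applying $(t\partial_t)^k$ to $E$, $E-I$ and $K$, with constants depending on $k$. Problem \eqref{resc} is equivalent to
\begin{equation}\label{duh}
u(t)=E(t)\bar u-\int_0^t\Big[E(t-t')\big(A(u)u_x\big)(t')+K(t-t')\,g\big(\Pi\bu(t',0)\big)\Big]dt'.
\end{equation}

\subsection{Local existence and propagation speed}

\begin{pro}\label{short}
There are $t_0\in\,]0,1]$ and $\delta_0>0$ such that, if $\|\bar u\|_{BV}\le\delta_0$, problem \eqref{resc} has a unique solution on $[0,t_0]$. It depends smoothly on $\bar u\in BV$, the map $t\mapsto u_t(t)\in W^{1,1}\cap C^1_b$ is smooth for $t>0$, and
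\begin{equation}\label{sh1}
\|u(t)\|_{BV}+\sqrt t\,\|u_x(t)\|_\infty+t^{-1/2}\|u(t)-\bar u\|_1+t\|u_t(t)\|_{W^{1,1}}\le C\|\bar u\|_{BV}.
\end{equation}
The derivative $z$ of $u$ in a direction $\bar z\in L^1\cap BV$ satisfies
\begin{equation}\label{sh2}
\|z(t)\|_1+\sqrt t\,\|z_x(t)\|_1\le C\|\bar z\|_1 .
\end{equation}
\end{pro}

\begin{proof}
Write $u=E(t)\bar u+y$. Take $y$ in the space of continuous maps $]0,t_0]\to W^{1,1}\cap C_b^1$ with finite norm $\sup_t(\|y\|_{W^{1,1}}+\sqrt t\|y_x\|_\infty)$. By \eqref{ker} and the embedding $W^{1,1}\subset L^\infty$, the integral in \eqref{duh} has Lipschitz constant $C\sqrt{t_0}$ on a small ball of this space. For small $t_0$ the contraction principle gives a fixed point and the first three bounds in \eqref{sh1}. Uniqueness in the whole class of solutions follows from the same computation in the norm $\sup_t(\|u\|_\infty+\sqrt t\|u_x\|_\infty)$.

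For regularity in time we use the parameter trick of \cite{An}. For $\tau\in[1/2,1]$, the function $u(\tau t)$ solves \eqref{duh} with kernels $E(\tau\,\cdot)$, $K(\tau\,\cdot)$ and with the integral multiplied by $\tau$. This contraction is smooth in $(\tau,\bar u,y)$, with uniformly bounded derivatives. Its fixed point is therefore smooth in $(\tau,\bar u)$, and it vanishes for $\bar u=0$. Differentiation at $\tau=1$ gives smoothness in $t$ and the bound on $tu_t$. The equation then gives smoothness in $x$.

Finally, differentiate \eqref{duh} in the direction $\bar z$. If $m$ is the supremum of the left side of \eqref{sh2}, then
\[
\|Az_x+(DA\cdot z)u_x\|_1+|\bz(t,0)|\le Cmt^{-1/2}.
\]
Hence $m\le C\|\bar z\|_1+C\sqrt{t_0}\,m$, which gives \eqref{sh2}.
\end{proof}

The same proof works on $\R$. Restarting it shows that solutions whose $BV$ norm stays small satisfy the bounds assumed in the next lemma.

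\begin{lem}\label{local}
There is $\beta$ with the following property. Let $\rho\ge2$, and let $B_\rho$ be either an interval of radius $\rho$ or the set $\{d<\rho\}$ with $\rho\le L/2$. Let $u,\tilde u$ solve the differential equation in \eqref{resc} on $B_\rho$, and in the second case also the junction conditions. Assume that $|u|,|\tilde u|\le\delta_0$, that $|u_x|,|\tilde u_x|\le1+t^{-1/2}$, and that $u(0)=\tilde u(0)$ on $B_\rho$. Then, on the concentric set $B_r$ with $r\le\rho-1$,
\[
\|u(t)-\tilde u(t)\|^2_{L^2(B_r)}\le Ce^{\beta t+r-\rho}.
\]
\end{lem}

\begin{proof}
The difference $z$ satisfies $|z_t-z_{xx}|\le C|z_x|+C(1+t^{-1/2})|z|$. Center the interval at $0$, and multiply by $\chi^2z$, where $\chi=e^{-|x|/2}\min\{1,\rho-|x|\}$. In the second case do this for $\bz$ on $[0,\rho]$, using a scalar product for which $\Pi$ is orthogonal. The boundary term is then $-\langle\bz,\Pi\bz_x\rangle(t,0)\le C|\bz(t,0)|^2$, and the trace inequality absorbs it. We obtain
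\[
\frac{d}{dt}\int\chi^2|z|^2\le C(1+t^{-1/2})\int\chi^2|z|^2+Ce^{-\rho},
\]
and conclude by Gronwall's lemma.
\end{proof}

\section{Gradient decomposition}\label{s:dec}

On a given edge $I$, let $\lambda_j^*$ be the eigenvalues of $A(0)$, with dual bases $r_j^*,l_j^*$ of right and left eigenvectors. Choose $c\in\,]0,1/2]$ so that, on all edges, the gaps between eigenvalues and the moduli of the nonzero eigenvalues are at least $4c$. Let $\kappa=2+\max|\lambda_j^*|$, the maximum being taken over all edges.

Up to the end of Section \ref{ss:junction}, $u$ is a solution of \eqref{resc} started at time $-t_0$, so that it has the regularity of Proposition \ref{short} on $[0,T]$. We assume that $T$ is finite and
\begin{equation}\label{standing}
T\le \frac{L}{2\kappa},\qquad |u|+|u_x|+|u_t|\le\sigma\quad\text{on }[0,T]\times\Gamma,
\end{equation}
with $\sigma$ small.

\subsection{Invariant directions}

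Extend $u(t,\cdot)$ from $I$ to $\R$ by its values at the ends. The construction below is the usual one in the theory of exponential dichotomies \cite{Cop}. The property we need is \eqref{null}.

\begin{lem}\label{frame}
There are $R=(r_1,\dots,r_n)$ and $\Lambda=\mathrm{diag}(\lambda_j)$, smooth on $[0,T]\times I$, such that
\begin{equation}\label{ric}
R_x=A(u)R-R\Lambda,\qquad|r_j-r_j^*|+|r_{j,x}|+|\lambda_j-\lambda_j^*|+|\lambda_{j,x}|\le C\sigma .
\end{equation}
Moreover, for all real numbers $\alpha,\alpha'$,
\begin{equation}\label{null}
|\alpha r_{j,x}-\alpha'r_{j,t}|(t,x)\le C\int_\R e^{-c|x-y|}\,|\alpha u_x-\alpha'u_t|(t,y)\,dy .
\end{equation}
\end{lem}

\begin{proof}
Fix $j$. We look for $r=r_j^*+\sum_{k\ne j}r^kr_k^*$ and set $\lambda_j=l_j^*A(u)r$. With $\tilde A=A(u)-A(0)$, the equation $r_x=(A(u)-\lambda_j)r$ becomes
\[
r^k_x=(\lambda_k^*-\lambda_j^*)r^k+F^k(u,r),\qquad F^k=l_k^*\tilde Ar-(l_j^*\tilde Ar)\,r^k,\qquad k\neq j.
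\]
Its bounded solutions on $\R$ are the solutions of $r^k=H_k*F^k(u,r)$. Here $H_k$ is the integrable fundamental solution of $\partial_x-(\lambda_k^*-\lambda_j^*)$, so $|H_k(x)|\le e^{-4c|x|}$. Since $F$ and $D_rF$ are $O(\sigma)$, this is a contraction on the unit ball of $C_b(\R)$, and it depends smoothly on $u\in C_b(\R)$. This proves \eqref{ric}.

Differentiate the integral equation in $x$ and in $t$. The functions $\dot r=\alpha r_x-\alpha'r_t$ and $\dot u=\alpha u_x-\alpha'u_t$ are bounded and satisfy $\dot r^k=H_k*(D_rF^k\dot r+D_uF^k\dot u)$. Hence
\[
|\dot r|\le Ce^{-4c|\cdot|}*(\sigma|\dot r|+|\dot u|).
\]
Since $e^{-4c|\cdot|}*e^{-c|\cdot|}\le Ce^{-c|\cdot|}$, iterating this inequality gives \eqref{null}.
\end{proof}

We take $\sigma$ so small that $|\lambda_j-\lambda_j^*|\le c/2$. In particular $|\lambda_j|\le\kappa-1$.

\subsection{The equations satisfied by the components}

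A \emph{perturbation} is a smooth solution $z\in C([0,T];W^{1,1}\cap C_b^1)$ of the linearized equation
\begin{equation}\label{lin}
z_t=(z_x-A(u)z)_x+\mathcal B(u_x,z),\qquad \mathcal B(a,b)=(DA(u)\cdot a)b-(DA(u)\cdot b)a .
\end{equation}
It is \emph{admissible} if in addition
\begin{equation}\label{linbc}
\bz(t,0)\in Y,\qquad\Pi\bz_x(t,0)=Dg(\bu(t,0))\,\bz(t,0).
\end{equation}
Both $u_x$ and $u_t$ are perturbations. The second is admissible, but in general the first is not. Set
\[
z=R\zeta,\qquad u_x=Rv,\qquad u_t=Rw,\qquad \eta=\zeta_x-\Lambda\zeta .
\]
By \eqref{ric} we have $z_x-A(u)z=R\eta$. Taking $z=u_x$ gives
\begin{equation}\label{flux}
w=v_x-\Lambda v .
\end{equation}
Let $\cL_ja=a_t+(\lambda_ja)_x-a_{xx}$. Inserting $z=R\zeta$ in \eqref{lin}, we find
\begin{equation}\label{comp}
\cL_j\zeta_j=\phi_j[z],\qquad R\,\phi[z]=\sum_j\big(\eta_jr_{j,x}-\zeta_jr_{j,t}\big)+\mathcal B(u_x,z).
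\end{equation}
At each point $(t,x)$, apply \eqref{null} with $\alpha=\eta_j(t,x)$ and $\alpha'=\zeta_j(t,x)$. Outside $I$ we have $u_x=0$, while $u_t$ equals its value at the nearest end. Therefore, at every time,
\begin{equation}\label{source}
\begin{split}
\|\phi[z]\|_1\le{}&C\sum_{j,k}\iint_{I\times I}e^{-c|x-y|}\big|\eta_j(x)v_k(y)-\zeta_j(x)w_k(y)\big|\,dx\,dy\\
&+C\|\mathcal B(u_x,z)\|_1+C\|\zeta\|_1\sum_{\partial I}|w| .
\end{split}
\end{equation}
Since $\mathcal B$ is antisymmetric,
\begin{equation}\label{B}
|\mathcal B(u_x,z)|\le C\sum_{j\ne k}|\zeta_jv_k|,\qquad\mathcal B(u_x,u_x)=0 .
\end{equation}

\section{BV estimates}\label{s:bv}

For a function on $[0,T]\times\Omega$, we denote by $\|\cdot\|$ its $L^1$ norm, and by $\|\cdot\|_\partial$ its $L^1$ norm on $[0,T]\times\partial\Omega$. If $a$ is the $j$-th component of a perturbation on an edge, we put
\begin{gather*}
D(a)=\|a(0)\|_1+\|\cL_ja\|,\\
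\cN_1(a)=D(a)+\|a\|_\partial+\|a_x\|_\partial,\qquad
\cN_\infty(a)=D(a)+\|a_x-\lambda_ja\|_\partial+\sup|a| .
\end{gather*}
For vectors such as $\zeta,v,w$, these quantities are summed over components and edges. They are finite because $T<\infty$.

\subsection{Elementary estimates}

The first lemma is the weighted $L^1$ inequality with boundary terms; compare \cite[Section 4]{Sp}.

\begin{lem}\label{kato}
Let $\Omega$ be an interval, a square $I\times I$, or one of the two halves into which the diagonal cuts the square. Let $W$ be a scalar classical solution of $W_t+\mathrm{div}(\vec\lambda W)-\Delta W=F$, with $W,\nabla W,F$ integrable and $\vec\lambda,\mathrm{div}\,\vec\lambda$ bounded. Let $P\ge0$ be bounded, Lipschitz and piecewise smooth. Assume that $P_t+\vec\lambda\cdot\nabla P+\Delta P\le-\omega$ in distributions, with $\omega$ bounded. Then
\begin{align*}
\int_\Omega P|W|(T)+\int_0^T\!\!\int_\Omega\omega|W|\le{}&\int_\Omega P|W|(0)+\|PF\|\\
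&+\int_0^T\!\!\int_{\partial\Omega}\Big(P\,\mathrm{sgn}(W)\,(\nabla W-\vec\lambda W)\cdot n-|W|\,\partial_nP\Big),
\end{align*}
where $n$ is the outer normal.
\end{lem}

\begin{proof}
Let $\psi(W)=\sqrt{W^2+\alpha^2}-\alpha$. Multiply the equation by $P\psi'(W)$, integrate by parts, drop the term $P\psi''|\nabla W|^2\ge0$, and let $\alpha\to0^+$.
\end{proof}

With $P\equiv1$, every component satisfies
\begin{equation}\label{mass}
\sup_t\|a(t)\|_1\le D(a)+\|a_x-\lambda_ja\|_\partial .
\end{equation}

\begin{lem}\label{near}
Every component $a$ satisfies $\|e^{-cd}a\|\le C\big(D(a)+\|a\|_\partial\big)$.
\end{lem}

\begin{proof}
Fix an end and let $x$ be the distance from it. In this coordinate the speeds are $\lambda=\pm\lambda_j$ and $\lambda^*=\pm\lambda_j^*$. Put $P_0=e^{-cx}$ if $\lambda^*>0$, and $P_0=1-e^{-cx}$ if $\lambda^*\le0$. In both cases $\lambda P_0'+P_0''\le-\frac12c^2e^{-cx}$.

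Let $P=\min\{P_0,\,2(1-e^{-\kappa d})\}$. Where the second function is the smaller one, $e^{-\kappa d}\ge1/2$, and so $\lambda P'+P''\le-\kappa$. The corners of $P$ are concave. Since $P$ vanishes on $\partial I$, Lemma \ref{kato} gives $\|e^{-cx}a\|\le C(D(a)+\|a\|_\partial)$. Now sum over the ends.
\end{proof}

\begin{lem}\label{grad}
Let $\Omega=I$ and $\omega=e^{-cd}$, or let $\Omega=I\times I$ and $\omega=e^{-c|x-y|}$. Suppose that $W$ is smooth, that $W,\nabla W$ are bounded and integrable, and that $|W_t-\Delta W|\le|F|+C|W|+C|\nabla W|$. Then, for all sufficiently large $\mu$,
\[
\|\omega\nabla W\|\le C\mu\|\omega W\|+\frac C\mu\Big(\|W(0)\|_1+\|F\|+\|\omega\,\partial_nW\|_\partial\Big).
\]
\end{lem}

\begin{proof}
The Neumann heat kernel $G_\Omega$ of $\Omega$ is given by even reflections, and $\log\omega$ is Lipschitz. Hence
\[
\int_\Omega\omega(X)|\nabla_XG_\Omega(t,X,X')|\,dX\le Ct^{-1/2}e^{Ct}\omega(X'),\qquad X'\in\overline\Omega .
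\]
Represent $W$ by Duhamel's formula with the kernel $e^{-\mu^2t}G_\Omega$, the interior source $W_t-\Delta W+\mu^2W$, and the boundary source $\partial_nW$. We have $\int_0^\infty t^{-1/2}e^{(C-\mu^2)t}dt\le C/\mu$. This gives the stated bound with an extra term $C\mu^{-1}\|\omega\nabla W\|$, which is absorbed.
\end{proof}

\subsection{Interaction functionals}

Let $b$ be a $j$-th component and $a$ a $k$-th component of two perturbations on the same edge. Define
\[
W[b,a](t,x,y)=\begin{cases}b(t,x)a(t,y),&j\ne k,\\ b(t,x)a(t,y)-a(t,x)b(t,y),&j=k.\end{cases}
\]

\begin{lem}\label{inter}
With $W=W[b,a]$ and $\omega=e^{-c|x-y|}$,
\[
\|\omega W\|+\|\omega\nabla W\|+\int_0^T\!\!\int_I|W(t,x,x)|\,dx\,dt\le C\,\cN_1(b)\,\cN_\infty(a).
\]
\end{lem}

\begin{proof}
Write $Q=\cN_1(b)\cN_\infty(a)$. The function $W$ solves the equation of Lemma \ref{kato} with $\vec\lambda=(\lambda_j(t,x),\lambda_k(t,y))$. The source $F$ is a sum of products of $\cL_jb$ with $a$, and of $\cL_ka$ with $b$. On each side of the square, the normal flux is a sum of products of the boundary flux of one factor with the other factor. By \eqref{mass},
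\begin{equation}\label{i1}
\|W(0)\|_1+\|F\|+\|(\nabla W-\vec\lambda W)\cdot n\|_\partial\le CQ .
\end{equation}
On a side $y=y_0\in\partial I$ we have $\omega\le e^{-cd(x)}$, and similarly on the other sides. Lemma \ref{near} therefore gives
\begin{equation}\label{i2}
\|\omega W\|_\partial\le C\sup|a|\;\|e^{-cd}b\|+C\|b\|_\partial\sup_t\|a(t)\|_1\le CQ .
\end{equation}

We use weights $P=P(\xi)$ with $\xi=x-y$, for which
\[
\vec\lambda\cdot\nabla P+\Delta P=\big(\lambda_j(x)-\lambda_k(y)\big)P'+2P''.
\]
If $\lambda_j^*>\lambda_k^*$, take $P=\int_\xi^\infty e^{-c|\xi'|}d\xi'$. Since $\lambda_j(x)-\lambda_k(y)\ge3c$, the expression above is at most $-c\omega$. The case $\lambda_j^*<\lambda_k^*$ is symmetric.

If $j=k$, take $P=1-e^{-c|\xi|}$ on each half of the square. Since $|\lambda_j(x)-\lambda_j(y)|\le c$, the expression is at most $-c^2\omega$. The diagonal contributes no boundary term, because both $P$ and $W$ vanish on it.

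In all cases $P\le C$ and $|\nabla P|\le C\omega$. Lemma \ref{kato}, \eqref{i1} and \eqref{i2} thus give $\|\omega W\|\le CQ$. The same two bounds give $\|\omega\partial_nW\|_\partial\le CQ$, so $\|\omega\nabla W\|\le CQ$ by Lemma \ref{grad}. Finally,
\[
|W(t,x,x)|\le C\int_{I\cap\{|y-x|<1\}}(|W|+|W_y|)(t,x,y)\,dy .\qedhere
\]
\end{proof}

\begin{pro}\label{sources}
Let $X=\cN_\infty(v)+\cN_\infty(w)+\cN_1(w)$. For every perturbation $z$,
\[
\|\phi[z]\|\le CX\cN_1(\zeta),\qquad\text{and moreover}\qquad\|\phi[u_x]\|\le CX^2 .
\]
\end{pro}

\begin{proof}
By \eqref{flux}, both for $j=k$ and for $j\ne k$,
\[
\eta_j(x)v_k(y)-\zeta_j(x)w_k(y)=\big(\partial_x-\lambda_j(x)\big)W[\zeta_j,v_k]-W[\zeta_j,w_k].
\]
The first bound follows from \eqref{source}, \eqref{B}, \eqref{mass} and Lemma \ref{inter}.

For $z=u_x$ the determinant in \eqref{source} is $w_j(x)v_k(y)-v_j(x)w_k(y)$. It equals $W[w_j,v_j]$ if $j=k$, and $W[w_j,v_k](x,y)-W[w_k,v_j](y,x)$ otherwise. The term $\mathcal B$ vanishes. Hence $\|\phi[u_x]\|\le C\cN_1(w)\cN_\infty(v)$.
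\end{proof}

\subsection{Estimates at the junctions}\label{ss:junction}

We first show that the two traces of a component are related almost as they would be for constant coefficients. Hats denote Laplace transforms in time. The function $e^{-\nu_\lambda(s)x}$ is the transform of the positive kernel $\frac xtG(t,x-\lambda t)$. Therefore
\[
\frac1{\kappa+\nu_\lambda(s)}=\int_0^\infty e^{-\kappa x}e^{-\nu_\lambda(s)x}\,dx
\]
is the transform of a function $h_\lambda\ge0$ with integral at most $1/\kappa$.

\begin{lem}\label{dtn}
Let $b$ be a component of a perturbation, written in terms of the distance $x$ from an end. Let $\lambda,\lambda^*$ be its speeds in this coordinate, and put $f=(\kappa b-b_x)(\cdot,0)$. For every $\gamma>0$, if $\sigma$ and $1/L$ are small enough in terms of $\gamma$, then
\[
\|b(\cdot,0)-h_{\lambda^*}*f\|_{L^1(0,T)}\le D(b)+\gamma\big(\|b\|_\partial+\|b_x\|_\partial\big).
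\]
\end{lem}

\begin{proof}
We split $b$ into a boundary layer and a remainder, each with its own equation and boundary condition, a device used in \cite{AB,Sp}. Here the layer is artificially damped, so that it decays in $x$ whatever the sign of $\lambda^*$.

Write $\nu=\nu_{\lambda^*}$, $h=h_{\lambda^*}$ and $B=\|b\|_\partial+\|b_x\|_\partial$. Extend $f$ by zero after $T$, so that $\|f\|_{L^1}\le\kappa B$. For $\theta\in\,]0,1]$ let $h^\theta=e^{-\theta t}h$, and define $\xi$ by
\[
\hat\xi(s,x)=\frac{e^{-\nu(s+\theta)x}}{\kappa+\nu(s+\theta)}\,\hat f(s).
\]
Then $\xi$ has zero initial datum, and
\[
\xi_t+\lambda^*\xi_x-\xi_{xx}+\theta\xi=0,\qquad(\kappa\xi-\xi_x)(\cdot,0)=f,\qquad\xi(\cdot,0)=h^\theta*f .
\]
By positivity of the kernels,
\begin{equation}\label{xi1}
\|\xi(\cdot,x)\|_{L^1(0,T)}\le e^{-\nu(\theta)x}B.
\end{equation}
Comparing transforms, we also see that $\xi$ is the time convolution of $2e^{-\theta t}G(t,x-\lambda^*t)$ with $f-(\kappa-\lambda^*/2)h^\theta*f$. Hence
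\begin{equation}\label{xi2}
\|\xi\|+\|\xi_x\|+\sup_{x\ge1}\|\xi_x(\cdot,x)\|_{L^1(0,T)}\le C_\theta B .
\end{equation}

Let $\cL=\partial_t+\partial_x(\lambda\,\cdot)-\partial_{xx}$. The remainder $y=b-\xi$ satisfies
\[
\cL y=\cL b+\theta\xi-\big((\lambda-\lambda^*)\xi\big)_x,\qquad y_x(t,0)=\kappa y(t,0).
\]
Apply Lemma \ref{kato} with $\omega=0$ and
\[
P=e^{-cx}\quad\text{if }\lambda^*>0,\qquad P=\min\{1,e^{\kappa(T-t)-x}\}\quad\text{if }\lambda^*\le0 .
\]
At $x=0$ the boundary term is $(\lambda-\kappa+P_x)|y|\le-|y|$. At the other end, if there is one, $P$ and $|P_x|$ are at most $e^{-cL}$ by \eqref{standing}. By \eqref{xi1}, $\theta\|P\xi\|$ is at most $\theta B/c$ if $\lambda^*>0$, and at most $\theta B/\nu(\theta)\le\sqrt\theta B$ if $\lambda^*\le0$. Together with \eqref{ric} and \eqref{xi2}, this gives
\[
\|y(\cdot,0)\|_{L^1(0,T)}\le D(b)+\big(C\sqrt\theta+C_\theta(\sigma+e^{-cL})\big)B .
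\]
Since $h^\theta\to h$ in $L^1$ as $\theta\to0$, it suffices to choose first $\theta$, and then $\sigma$ and $L$.
\end{proof}

We use the Paley--Wiener theorem in the following form \cite[Chapter 2, Theorem 4.1]{GLS}. Let $\mathcal W$ be the algebra of Laplace transforms of matrix functions in $L^1(0,\infty)$. If $m\in\mathcal W$ and $\det(I+m(s))\neq0$ for $\mathrm{Re}\,s\ge0$, then $(I+m)^{-1}\in I+\mathcal W$.

\begin{pro}\label{junction}
Assume \eqref{Lop}, and let $\sigma$ and $1/L$ be small. Then every admissible perturbation satisfies $\cN_1(\zeta)\le CD(\zeta)$.
\end{pro}

\begin{proof}
Put $D=D(\zeta)$ and $B=\|z\|_\partial+\|z_x\|_\partial$. By \eqref{ric} it suffices to prove $B\le CD$.

\emph{Step 1: the trace of the derivative.} The function $y=(I-\Pi)\bz$ vanishes at $x=0$, and $|y_t-y_{xx}|\le C(|\bz|+|\bz_x|)$. Apply Lemma \ref{kato} to each of its entries on $[\alpha,1]$, with $P=(1-x)^2$ and $\omega=-2$. As $\alpha\to0$, the boundary term tends to minus the modulus of the corresponding entry of $y_x(t,0)$. This bounds $(I-\Pi)\bz_x(\cdot,0)$, while \eqref{linbc} bounds $\Pi\bz_x(\cdot,0)$. Thus
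\[
\|z_x\|_\partial\le C\big(\|z\|_\partial+\|z(0)\|_1+\|e^{-cd}z\|+\|e^{-cd}z_x\|\big).
\]
Estimate the last term by Lemma \ref{grad}, with $\mu$ so large that $C\mu^{-1}\|z_x\|_\partial$ is absorbed. Lemma \ref{near} then gives
\begin{equation}\label{j1}
B\le C(D+\|z\|_\partial).
\end{equation}

\emph{Step 2: the trace of the perturbation.} If $Y=\{0\}$ we are done. Otherwise let $b_0=\bz(\cdot,0)$ and $b_1=\bz_x(\cdot,0)$, extended by zero after $T$. Define $\varrho$ by
\[
\hat\varrho=\hat b_0-(\kappa+\nu_{\bA})^{-1}(\kappa\hat b_0-\hat b_1)=(\kappa+\nu_{\bA})^{-1}(\nu_{\bA}\hat b_0+\hat b_1).
\]
By \eqref{ric}, the traces of $\zeta_j$ and $\zeta_{j,x}$ differ from those of $l_j^*z$ and $l_j^*z_x$ by at most $C\sigma(|b_0|+|b_1|)$. Lemma \ref{dtn} therefore gives
\[
\|\varrho\|_{L^1(0,T)}\le CD+C(\gamma+\sigma)B.
\]
By \eqref{linbc}, $b_0\in Y$ and $\Pi b_1=Dg(0)b_0+b_2$, where $|b_2|\le C\sigma|b_0|$. Hence
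\begin{equation}\label{volt}
\frac{M(s)}{\sqrt{s+1}}\,\hat b_0=\Pi\,\frac{\kappa+\nu_{\bA}(s)}{\sqrt{s+1}}\,\hat\varrho-\frac{\hat b_2}{\sqrt{s+1}} .
\end{equation}
The function $(s+1)^{-1/2}$ belongs to $\mathcal W$. So does $\sqrt{s+\alpha}-\sqrt{s+1}$ for every $\alpha\ge0$, because it is the transform of $(e^{-t}-e^{-\alpha t})/(2\sqrt\pi\,t^{3/2})$. It follows that $M/\sqrt{s+1}$ and $(\kappa+\nu_{\bA})/\sqrt{s+1}$ lie in $I+\mathcal W$. By \eqref{Lop}, the first of them has an inverse in $I+\mathcal W$.

All these convolutions are causal, so \eqref{volt} yields $\|z\|_\partial\le CD+C(\gamma+\sigma)B$, with $C$ independent of $T$ and $\gamma$. We conclude from \eqref{j1} by taking $\gamma$ and $\sigma$ small.
\end{proof}

\subsection{The bound on the total variation}

\begin{pro}\label{BV}
Assume \eqref{Lop}. If $\delta_1=\|\bar u\|_{BV}$ and $1/L$ are small, the solution of \eqref{resc} exists for all finite $t\le L/(2\kappa)$ and satisfies $\|u(t)\|_{BV}\le C\delta_1$. Moreover $X\le C\delta_1$ on every interval $[t_0,T]$ in this range.
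\end{pro}

\begin{proof}
We apply the preceding results on $[t_0,T]$. Put
\[
Z=D(v)+D(w),\qquad m=\sup_{0\le t\le T}\|u(t)\|_{BV}.
\]
Both are continuous in $T\ge t_0$. By \eqref{sh1}, both are at most $C\delta_1$ when $T=t_0$.

Suppose that $m$ is below a small fixed threshold. Proposition \ref{short}, restarted at time $t-t_0$, gives \eqref{standing} with $\sigma=Cm$. Since $u_t$ is admissible, $\cN_1(w)\le CZ$. By \eqref{flux} the boundary flux of $v$ is the trace of $w$, so \eqref{mass} gives $\|u_x(t)\|_1\le CZ$. Also $|\bu(t,0)|\le C\delta_1+C\|w\|_\partial$. Hence
\[
m\le C(\delta_1+Z),\qquad X\le C(Z+\sigma)\le C(\delta_1+Z).
\]
Proposition \ref{sources} now yields $Z\le C\delta_1+C(\delta_1+Z)^2$. For small $\delta_1$, continuity implies that $Z$, $m$ and $X$ stay below $C\delta_1$. The threshold is thus never reached, and Proposition \ref{short} continues the solution.
\end{proof}

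\section{Stability estimates}\label{s:stab}

\subsection{Stability with respect to the data and to time}

Let $u^\alpha$ be the solution of \eqref{resc} with datum $\alpha\bar u+(1-\alpha)\bar v$, where $\alpha\in[0,1]$. We may assume that $\bar u-\bar v\in L^1$. By Proposition \ref{short}, $z=\partial_\alpha u^\alpha$ is an admissible perturbation of $u^\alpha$ on $[t_0,T]$. Propositions \ref{sources}, \ref{junction} and \ref{BV} give
\[
\cN_1(\zeta)\le CD(\zeta)\le C\|z(t_0)\|_1+C\delta\,\cN_1(\zeta).
\]
We absorb the last term, and then use \eqref{mass} on $[t_0,T]$ and \eqref{sh2} on $[0,t_0]$. The result is
\[
\sup_{t\le T}\|z(t)\|_1+\int_0^T|\bz(t,0)|\,dt\le C\|\bar u-\bar v\|_1 .
\]
Integration in $\alpha$ gives \eqref{stab} in the rescaled variables. Next, \eqref{sh1} on consecutive intervals of length at most $t_0$ gives $\|u(t+h)-u(t)\|_1\le C(h+\sqrt h)$.

In the original variables we have proved \eqref{bv}--\eqref{stab} up to time $\ell/(2\kappa)$, which is infinite for a star. For any other network, finitely many restarts reach a given $T$, after decreasing $\delta$ and increasing $C_0$.

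\subsection{Necessity of the determinant condition}

Suppose that \eqref{stab} holds. Fix $\bar\bz\in C_c^\infty([0,\infty[\,;\R^N)$. For small $\ee$ it defines a function $\bar z$ on the rescaled network. Differentiate at $\alpha=0$ the solution of \eqref{resc} with datum $\alpha\bar z$. Proposition \ref{short} allows this on any bounded time interval, and bounds $z$ and $\sqrt t\,z_x$ there uniformly in $\ee$.

As $\ee\to0$, the proof of Lemma \ref{local} shows that $\bz(t)$ converges in $L^2_{loc}$, and hence locally uniformly for $t>0$. The limit solves
\begin{equation}\label{star}
\bz_t+\bA\bz_x=\bz_{xx}\quad(x>0),\qquad\bz(t,0)\in Y,\qquad\Pi\bz_x(t,0)=Dg(0)\bz(t,0).
\end{equation}
By \eqref{stab} with $\bar v=0$, its trace $b_0=\bz(\cdot,0)$ belongs to $L^1(0,\infty)$.

Take the Laplace transform of \eqref{star} for large real $s$, multiply by $e^{-(\nu_{\bA}(s)+\bA)x}$, and integrate in $x$. Since $\nu_{\bA}^2+\bA\nu_{\bA}=s$, we obtain
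\[
M(s)\hat b_0(s)=\Pi\int_0^\infty e^{-(\nu_{\bA}(s)+\bA)x}\,\bar\bz(x)\,dx .
\]
Both sides are analytic for $\mathrm{Re}\,s>0$ and continuous up to the imaginary axis. The identity therefore holds for all $\mathrm{Re}\,s\ge0$. For fixed $s$, the right sides span the complexification of $Y$ as $\bar\bz$ varies. Thus $M(s)$ is onto, which is \eqref{Lop}.

Finally, suppose that $M(s)b=0$ with $b\ne0$ and $\mathrm{Re}\,s>0$. Then $e^{st}e^{-\nu_{\bA}(s)x}b$ is an unbounded solution of \eqref{star} with datum in $W^{1,1}$. If \eqref{bv} held, the same linearization would give $\|\bz(t)\|_\infty\le C\,C_0\|\bar\bz\|_{BV}$ for all $t$. This would hold first for compactly supported data, and then for $W^{1,1}$ data by approximation, a contradiction. The proof of Theorem \ref{T1} is complete.

\section{The vanishing viscosity limit}\label{s:limit}

We use the following results of \cite[Theorem 1 and Section 14]{BB}, valid for data on $\R$ with small $BV$ norm.
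\begin{itemize}
\item The viscous flow $S^\ee_t$ is globally defined. It increases total variations and $L^1$ distances by at most a factor independent of $t$ and $\ee$.
\item As $\ee\to0$ it converges in $L^1_{loc}$ to a semigroup $S_t$. In the conservative case the trajectories of $S_t$ are weak solutions.
\item The trajectory of a small Riemann datum is self-similar. It is locally constant except where $x/t$ is close to one of the $\lambda_j^*$.
\end{itemize}

Let $\cP^\ee_t$ be the flow of \eqref{visc} on $\Gamma$. Let $\Sigma^\ee_t$ be the flow on the star that has one half line, with matrix $A_i$, for each end $i$, and the same $\Pi$ and $g$. Theorem \ref{T1} applies to $\Sigma^\ee_t$ for all times and, by scaling, for all $\ee$. We fix $\delta_*$ so small that these results cover the data in the proof of Lemma \ref{stat}(1) and their trajectories. We then take $\delta'$ much smaller than $\delta$ and $\delta_*$. Constants may now depend on $T$ and $\ell$.

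In the original variables, Lemma \ref{local} has two consequences. If two families of solutions have the same data on $B_\rho$, their difference tends to zero in $L^1(B_{\rho-\beta t})$. If they have the same data on $\{x>x_0\}$, summing the exponential bounds shows that the difference tends to zero in $L^1(x>x_0+\beta t)$. Therefore
\begin{equation}\label{interior}
\cP^\ee_h\bar u-S_h\bar u\to0\qquad\text{in }L^1(d>\beta h)
\end{equation}
whenever $\bar u$ is small in $BV$ and eventually constant on each half line. By truncation and $L^1$ stability, \eqref{interior} also holds for all $\bar u\in L^1$ that are small in $BV$. The same is true for $\Sigma^\ee_h$.

\subsection{Stationary states at a junction}

\begin{lem}\label{stat}
(1) If $U\in\cG$, then $\|\Sigma^\ee_tU-U\|_1\to0$ as $\ee\to0$, for every $t$.

(2) If $|U|$ is small enough and $\liminf_{\tau\to\infty}\tau^{-1}\|\Sigma^1_\tau U-U\|_1=0$, then $U\in\cG$.
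\end{lem}

\begin{proof}
(1) Let $V$ be as in Definition \ref{germ}. Let $U^\rho$ equal $V(\infty)$ for $x<\rho$ and $U$ for $x>\rho$, and take $h\le\rho/(3\beta)$. By \eqref{interior} and (ii), $\Sigma^\ee_hU^\rho-U^\rho\to0$ in $L^1(x>\beta h)$.

Replacing $U^\rho$ by $V(x/\ee)$ on $[0,\rho]$ changes it by $o(1)$ in $L^1$. By (i), $V(x/\ee)$ is a stationary solution. Hence \eqref{stab} and Lemma \ref{local} give convergence on $\{x<2\beta h\}$ as well. Writing $t=kh$ with $k$ a large integer, we get
\[
\|\Sigma^\ee_tU^\rho-U^\rho\|_1\le Ck\|\Sigma^\ee_hU^\rho-U^\rho\|_1\to0 .
\]
Therefore $\limsup_\ee\|\Sigma^\ee_tU-U\|_1\le C\rho$ for every $\rho>0$.

(2) Let $u(t)=\Sigma^1_tU$. Proposition \ref{BV} and Lemma \ref{near} give
\[
\int_{t_0}^\infty\!\!\int_0^\infty e^{-cx}|u_t|\,dx\,dt<\infty.
\]
Since $u,u_x,u_{xx}$ are bounded for $t\ge t_0$, it follows that $u(t)$ converges in $C^1_{loc}([0,\infty[)$ to some $V$. Integrating the equation over $[t,t+1]$ and letting $t\to\infty$, we see that $V$ satisfies (i). Moreover $\|V\|_{BV}\le C|U|$. Thus $U'=V(\infty)$ exists, and $V'(x)\to0$ because $V'$ is integrable and Lipschitz.

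Given $\gamma>0$, choose $\rho$ and $t_1$ such that $|u-U'|+|u_x|\le\gamma$ on $[t_1,\infty[\,\times[\rho,\rho+1]$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ for $x\le\rho$ and $\chi=1$ for $x\ge\rho+1$. The function $\tilde u=U'+\chi(u-U')$ solves the uncoupled viscous systems on $\R$, up to a residual whose $L^1$ norm is at most $C\gamma$ at each time. The error formula for Lipschitz semigroups \cite[Theorem 2.9]{Br} bounds the distance from the exact trajectory by a constant times the time integral of this residual:
\[
\|\tilde u(\tau)-S^1_{\tau-t_1}\tilde u(t_1)\|_1\le C\gamma(\tau-t_1).
\]
Let $J$ be the Riemann datum with states $U'$ and $U$. Then $\|\tilde u(t_1)-J\|_1<\infty$, and by hypothesis $\|\tilde u(\tau_k)-J\|_1=o(\tau_k)$ along a sequence $\tau_k\to\infty$. With $\ee_k=1/(\tau_k-t_1)$, scaling gives
\[
\|S_1J-J\|_1\le\liminf_k\|S_1^{\ee_k}J-J\|_1=\liminf_k\ee_k\|S^1_{\tau_k-t_1}J-J\|_1\le C\gamma .
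\]
Hence $S_1J=J$, and (ii) follows by self-similarity.
\end{proof}

\subsection{Convergence and uniqueness}

It suffices to work on a bounded time interval. Let $t\mapsto u(t)\in L^1(\Gamma)$ be any Lipschitz map with small $BV$ norm. Fix $\tau$ and put $U=\bu(\tau,0^+)$. Replacing $u(\tau)$ by $U$ on $\{d<2\beta h\}$ changes it by $o(h)$ in $L^1$. So \eqref{stab} and Lemma \ref{local} give
\begin{equation}\label{c1}
\limsup_{\ee\to0}\|\cP^\ee_hu(\tau)-\Sigma^\ee_hU\|_{L^1(d<\beta h)}=o(h)\qquad\text{as }h\to0^+ .
\end{equation}
For a.e.\ $\tau$ we also have
\begin{equation}\label{c2}
\|u(\tau+h)-U\|_{L^1(d<\beta h)}=o(h).
\end{equation}
To see this, restrict the finite measure $|u_t|$ to $\{0<d<1/k\}$ and project it on the time axis. The projection has a bounded density $m_k$, and $m_k\downarrow0$ a.e. At a common Lebesgue point $\tau$ of the $m_k$,
\[
\limsup_{h\to0^+}h^{-1}\|u(\tau+h)-u(\tau)\|_{L^1(d<\beta h)}\le m_k(\tau)\qquad\text{for every }k,
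\]
which implies \eqref{c2}.

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Existence.} By \eqref{bv}, \eqref{time} and Helly's theorem, some sequence $u^{\ee_m}(t)$ converges in $L^1_{loc}$ for every $t$. By \eqref{interior} it converges in $L^1$. The limit $u$ is Lipschitz in time, and \eqref{stab} gives $\cP^{\ee_m}_hu(\tau)\to u(\tau+h)$. Property (a) now follows from \eqref{interior}.

At a time where \eqref{c2} holds, \eqref{c1} and \eqref{interior} give
\[
\limsup_m\|\Sigma^{\ee_m}_hU-U\|_1=o(h).
\]
Since $\|\Sigma^\ee_hU-U\|_1=\ee\|\Sigma^1_{h/\ee}U-U\|_1$, Lemma \ref{stat}(2) shows that $U\in\cG$. Thus $u$ is a $\cG$-solution.

\emph{Uniqueness and convergence.} Let $u$ be any $\cG$-solution with the stated bound. Fix $t$ and set
\[
\psi(\tau)=\limsup_{\ee\to0}\|\cP^\ee_{t-\tau}u(\tau)-u(t)\|_1,\qquad0\le\tau\le t .
\]
By \eqref{stab},
\[
|\psi(\tau+h)-\psi(\tau)|\le C\limsup_{\ee\to0}\|\cP^\ee_hu(\tau)-u(\tau+h)\|_1 .
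\]
The right side is $O(h)$ by \eqref{time}, so $\psi$ is Lipschitz. The region $\{d>\beta h\}$ contributes nothing to it, by (a) and \eqref{interior}. For a.e.\ $\tau$ the region $\{d<\beta h\}$ contributes $o(h)$, by \eqref{c1}, \eqref{c2}, (b) and Lemma \ref{stat}(1).

Hence $\psi'=0$ a.e., and $\psi(0)=\psi(t)=0$. So the whole family $\cP^\ee_t\bar u$ converges to $u(t)$, and $u$ is unique. The Lipschitz estimate follows from \eqref{time} and \eqref{stab}.
\end{proof}

\section{Examples of junction conditions}\label{s:ex}

We begin with two observations. First, suppose that $\bA$ and $\Pi$ are symmetric for some scalar product, and that $\langle M(0)b,b\rangle\ge0$ on $Y$. For $s\ne0$ with $\mathrm{Re}\,s\ge0$ we have $\mathrm{Re}\sqrt{s+\lambda^2/4}>|\lambda|/2$. Hence, for complex $b\ne0$,
\[
\mathrm{Re}\langle M(s)b,b\rangle>\mathrm{Re}\langle M(0)b,b\rangle\ge0 .
\]
In this case \eqref{Lop} is equivalent to the invertibility of $M(0)$. Note that $\nu_{\bA}(0)=\bA^-$, where $\bA^\pm=(|\bA|\pm\bA)/2$.

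Second, suppose that $\bA$ is invertible. Then there are no small stationary jumps, so $U=V(\infty)$ in Definition \ref{germ}. In the frame of Lemma \ref{frame}, the components of $V'$ solve $v_j'=\lambda_jv_j$. Those with positive speed vanish, since $V'$ is integrable. Consequently
\begin{equation}\label{stable}
\mathrm{dist}\,(V'(0),\mathbb E_-)\le C\delta_*|V'(0)| .
\end{equation}
If $V'(0)$ also lies in a fixed subspace that meets $\mathbb E_-$ only at $0$, and $\delta_*$ is small, then $V'(0)=0$ and $V$ is constant.

\begin{proof}[Proof of Theorem \ref{T3}]
(1) Here $Y$ consists of the traces that agree at each vertex, $\Pi$ takes the average at each vertex, and $g$ is the average of the $f_i$. The entropy Hessian, used on every end, makes $\bA$ and $\Pi$ symmetric. At a vertex with $m$ ends, the block of $M(0)$ is
\[
\frac1m\sum_i\big(A_i(0)+A_i(0)^-\big)=\frac1m\sum_iA_i(0)^+ .
\]
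This is a sum of nonnegative symmetric matrices. It is invertible exactly when their ranges span $\R^n$. The first observation concludes the proof.

(2) The matrix $Dg(0)$ is a projection onto $\mathbb E_+$. So $M(s)$ is block triangular on $\mathbb E_+\oplus\mathbb E_-$. Its eigenvalues are $1+\nu_\lambda(s)$ for the positive eigenvalues $\lambda$ of $\bA$, and $\nu_\lambda(s)$ for the negative ones. All have positive real part, so \eqref{Lop} holds.

A layer satisfies $V'(0)=g(V(0))\in\mathbb E_+$. By \eqref{stable} it is constant, and then $\Psi(U)=0$. Conversely, every small zero of $\Psi$ is a constant layer.
\end{proof}

\begin{rem}[Gas pipelines]
Take a star of identical pipes, oriented away from the junction. The unknowns are $(\rho,q)$, the flux is $(q,\,q^2/\rho+p(\rho))$, and the reference state is $(\rho^*,0)$, with $\rho^*>0$ and $p'(\rho^*)=a^2$, $a>0$. At $x=0$ require that the $\rho_i$ be equal, that $\sum_iq_i=0$, and that $\sum_i\rho_{i,x}=0$. Require also that one of the following quantities be independent of $i$:
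\[
\text{(P)}\quad q_{i,x};\qquad\qquad\text{(M)}\quad q_i^2/\rho_i+p(\rho_i)-\ee q_{i,x}.
\]
Both $\bA$ and $\Pi$ are symmetric for the form $\sum_i(a^2\rho_i^2+q_i^2)$ on perturbations. In both cases $Dg(0)=0$, so $M(0)=\Pi\bA^-|_Y$. Its kernel is $Y\cap\mathbb E_+$, where $\mathbb E_\pm=\{q_i=\pm a\rho_i\text{ for all }i\}$. This intersection is trivial, so \eqref{Lop} holds.

In case (P) we have $g=0$ and $\ker\Pi\cap\mathbb E_-=\{0\}$. By \eqref{stable} all layers are constant. The limit therefore satisfies conservation of mass and equality of the pressures, the coupling of \cite{BHK}.

In case (M) we use that $f(V_i)-V_i'$ is constant along a layer. The traces of the limit then satisfy $\sum_iq_i=0$, with $q_i^2/\rho_i+p(\rho_i)$ independent of $i$. These are the coupling equations of \cite{CG}. Their linearization has kernel $Y$, so by Theorems \ref{T2} and \ref{T3}(2) they determine the limit uniquely.
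\end{rem}

\begin{rem}[An unstable Kirchhoff junction]
The common entropy in Theorem \ref{T3}(1) cannot be dropped. Impose \eqref{Kir} on two half lines with linear fluxes
\[
A_1=\begin{pmatrix}1&4\\0&-1\end{pmatrix},\qquad A_2=\begin{pmatrix}-1&0\\4&1\end{pmatrix}.
\]
The eigenvectors with positive eigenvalue are $(1,0)$ and $(0,1)$. They span $\R^2$, and the hyperbolic coupling $A_1u_1+A_2u_2=0$ is transversal. However,
\[
M(s)=\sqrt{s+1/4}\;I+\begin{pmatrix}0&1\\1&0\end{pmatrix}
\]
is singular at $s=3/4$. The viscous problem thus has solutions growing like $e^{3t/(4\ee)}$, although the hyperbolic problem is well posed.
\end{rem}

\begin{thebibliography}{99}
\bibitem{AB} F. Ancona, S. Bianchini, Vanishing viscosity solutions of hyperbolic systems of conservation laws with boundary, in \emph{WASCOM 2005}, World Scientific, 2006.
\bibitem{AMS} F. Ancona, A. Marson, L. V. Spinolo, Existence of vanishing physical viscosity solutions of characteristic initial-boundary value problems for systems of conservation laws, arXiv:2401.14865.
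\bibitem{ACD} B. Andreianov, G. M. Coclite, C. Donadello, Well-posedness for a monotone solver for traffic junctions, arXiv:1605.01554.
\bibitem{AKR} B. Andreianov, K. H. Karlsen, N. H. Risebro, A theory of $L^1$-dissipative solvers for scalar conservation laws with discontinuous flux, \emph{Arch. Ration. Mech. Anal.} 201 (2011).
\bibitem{An} S. Angenent, Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).
\bibitem{BHK} M. K. Banda, M. Herty, A. Klar, Coupling conditions for gas networks governed by the isothermal Euler equations, \emph{Netw. Heterog. Media} 1 (2006).
\bibitem{BB} S. Bianchini, A. Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, \emph{Ann. of Math.} 161 (2005), 223--342.
\bibitem{Br} A. Bressan, \emph{Hyperbolic Systems of Conservation Laws}, Oxford University Press, 2000.
\bibitem{BCGHP} A. Bressan, S. \v Cani\'c, M. Garavello, M. Herty, B. Piccoli, Flows on networks: recent results and perspectives, \emph{EMS Surv. Math. Sci.} 1 (2014).
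\bibitem{CoG} G. M. Coclite, M. Garavello, Vanishing viscosity for traffic on networks, \emph{SIAM J. Math. Anal.} 42 (2010).
\bibitem{CG} R. M. Colombo, M. Garavello, On the Cauchy problem for the $p$-system at a junction, \emph{SIAM J. Math. Anal.} 39 (2008).
\bibitem{CHS} R. M. Colombo, M. Herty, V. Sachers, On $2\times2$ conservation laws at a junction, \emph{SIAM J. Math. Anal.} 40 (2008).
\bibitem{Cop} W. A. Coppel, \emph{Dichotomies in Stability Theory}, Lecture Notes in Math. 629, Springer, 1978.
\bibitem{F} B. Fornet, Viscous approach for linear hyperbolic systems with discontinuous coefficients, \emph{Ann. Fac. Sci. Toulouse Math.} 18 (2009).
\bibitem{GLS} G. Gripenberg, S.-O. Londen, O. Staffans, \emph{Volterra Integral and Functional Equations}, Cambridge University Press, 1990.
\bibitem{GN} F. R. Guarguaglini, R. Natalini, Vanishing viscosity approximation for linear transport equations on finite starshaped networks, arXiv:2008.03702.
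\bibitem{GMWZ} O. Gu\`es, G. M\'etivier, M. Williams, K. Zumbrun, Viscous boundary layers in hyperbolic-parabolic systems with Neumann boundary conditions, arXiv:1207.6782.
\bibitem{H} Y. Holle, Kinetic relaxation to entropy based coupling conditions for isentropic flow on networks, arXiv:1908.03110.
\bibitem{HHW} Y. Holle, M. Herty, M. Westdickenberg, New coupling conditions for isentropic flow on networks, arXiv:2004.09184.
\bibitem{MV} J. Meng, A. F. Vasseur, Weak-BV stability and inviscid limits for barotropic flows with outflow boundary conditions, arXiv:2610.07574.
\bibitem{Sp} L. V. Spinolo, Vanishing viscosity solutions of a $2\times2$ triangular hyperbolic system with Dirichlet conditions on two boundaries, \emph{Indiana Univ. Math. J.} 56 (2007).
\end{thebibliography}
\end{document}
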